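# Coarse embeddings into arithmetic groups: products of trees and higher rank lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irreducible higher rank lattice we find the largest $k$ such that $F_2^k$ coarsely embeds. It is the real rank or one less, and an algebraic condition decides which. For $\mathrm{SL}_n(\mathbb Z)$ it is $n-2$. We also show that if a lattice $\Gamma$ in a simple Lie group of real rank $r\ge2$ coarsely embeds in a discrete subgroup $\Lambda$ of a semisimple group of real rank $r$, then $\Lambda$ contains either a copy of a finite-index subgroup of $\Gamma$ or a cocompact lattice of rank $r$. Both results come from turning a coarse embedding into a measure invariant under a maximal split torus.

## 1. Introduction

Hagen and Sisto [HS] proposed to study a group through the largest $k$ for which it contains a coarsely embedded copy of $F_2^k$. We call this number the *tree rank*. It cannot increase on passing to a subgroup, or to any coarsely embedded group. They computed it for mapping class groups, Torelli groups and many hierarchically hyperbolic groups, and used it to obstruct coarse embeddings between such groups.

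We treat these two problems for lattices in semisimple Lie groups. For cocompact lattices the tree rank is known to equal the real rank, by work of Bensaid [Be], Fisher–Whyte [FW] and Bensaid–Nguyen [BN]. A non-uniform lattice still contains quasiflats of that dimension, but it may not have enough of them to form a product of trees.

**Theorem 1.** *Let $n\geq3$. Then $F_2^k$ coarsely embeds in $\mathrm{SL}_n(\mathbb Z)$ if and only if it quasi-isometrically embeds, and this happens if and only if $k\le n-2$.*

All semisimple groups below are linear. Let $H$ be one, of real rank $r$. A *full product* in $H$ is a subgroup $\Lambda_1\cdots\Lambda_m$ with $\Lambda_i<L_i$, where:

- the $L_i$ are pairwise commuting semisimple subgroups whose real ranks add up to $r$;
- either $\Lambda_i$ is a cocompact lattice in $L_i$, or $L_i$ has real rank one and $\Lambda_i$ is a convex cocompact non-abelian free group.

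**Theorem 2.** *Let $\Gamma$ be an irreducible lattice in a connected semisimple group without compact factors, of real rank $r\ge2$. For every subgroup $\Lambda\le\Gamma$ the following are equivalent.*

1. *$F_2^r$ coarsely embeds in $\Lambda$.*
2. *$F_2^r$ quasi-isometrically embeds in $\Lambda$.*
3. *$\Lambda$ contains a full product.*

*The tree rank of $\Gamma$ is $r$ if $\Gamma$ contains a full product, and $r-1$ otherwise. In both cases it is attained by a quasi-isometric embedding.*

The subgroup $\Lambda$ need not be finitely generated; see Section 2.1 for the metric.

**Example 1.** The group $\mathrm{Sp}_{2g}(\mathbb Z)$ contains $\mathrm{SL}_2(\mathbb Z)^g$, so its tree rank is $g$.

**Example 2.** Let $E$ be a number field with $r\ge2$ archimedean places. The tree rank of $\mathrm{SL}_2(\mathcal O_E)$ is $r$ if $E$ is a CM field, and $r-1$ otherwise (Section 3.2).

In $\mathrm{SL}_n(\mathbb R)$ no ambient lattice is needed, and the invariant recognises cocompact lattices among all discrete subgroups.

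**Theorem 3.** *Let $n\ge3$. A discrete subgroup of $\mathrm{SL}_n(\mathbb R)$ contains a coarsely embedded $F_2^{n-1}$ if and only if it is a cocompact lattice.*

The method also applies when the source is a lattice. We call two groups *commensurable* if they have isomorphic finite-index subgroups.

**Theorem 4.** *Let $\Gamma$ be a lattice in a connected simple group of real rank $r\ge2$. Let $\Lambda$ be any discrete subgroup of a semisimple group $H$ of real rank $r$. Suppose that $\Gamma$ coarsely embeds in $\Lambda$.*

*Then $H$ has a subgroup $J$, an almost direct product of a simple group of real rank $r$ and a compact group, such that $\Lambda\cap J$ is a lattice in $J$. This lattice is cocompact or commensurable with $\Gamma$.*

The cocompact alternative cannot be removed, since $\Gamma$ coarsely embeds in every cocompact lattice of its ambient group.

**Corollary 5.** *Let $r\geq 2$.*

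1. *$\mathrm{SL}_{r+1}(\mathbb Z)$ coarsely embeds in a discrete subgroup $\Lambda<\mathrm{SL}_{r+1}(\mathbb R)$ if and only if $\Lambda$ is a cocompact lattice or a lattice commensurable with $\mathrm{SL}_{r+1}(\mathbb Z)$.*
2. *Let $\Lambda$ be $\mathrm{SL}_{r+1}(\mathbb Z)$ or $\mathrm{Sp}_{2r}(\mathbb Z)$. A lattice in a simple group of real rank $r$ coarsely embeds in $\Lambda$ if and only if it is commensurable with $\Lambda$.*

*Proof.* The groups $H$ in question are split, and the root systems $A_r$ and $C_r$ have no proper irreducible closed subsystem of rank $r$. So $J=H$ in Theorem 4. The converses are clear. ∎

In particular $\mathrm{SL}_{r+1}(\mathbb Z)$ does not coarsely embed in $\mathrm{Sp}_{2r}(\mathbb Z)$, although there is a quasi-isometric embedding between the corresponding symmetric spaces [FW].

The closest earlier result to Theorem 4 is due to Fisher and Nguyen [FN]. They consider quasi-isometric embeddings between non-uniform lattices of equal rank, under hypotheses which include conformality of all embeddings between the two Weyl chamber patterns, and prove that these maps are at bounded distance from virtual homomorphisms. Theorem 4 allows coarse embeddings, arbitrary discrete targets and arbitrary patterns. It produces a homomorphism, but does not say that the given map is close to one. For non-uniform lattices in $\mathrm{SL}_n(\mathbb R)$ it contains the quasi-isometric classification due to Eskin [Es]. We do not know of earlier proofs of Theorems 1–4 even for quasi-isometric embeddings.

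### 1.1. Outline of paper and proofs

Section 2 collects background. Section 3 states the main technical result, Theorem 3.1, and deduces Theorems 1–3. Theorem 3.1 is proved in Sections 4 and 5, and Theorem 4 in Section 6.

We restrict a coarse embedding to a random flat of the source. Nearby flats diverge exponentially, so a count shows that the restriction is close to a quasi-isometric embedding. Counts of this kind appear in [HuS] and [HS]. We make the randomness stationary by using an amenable group, as Shalom [Sh] does for couplings and as is done for lattice actions in [BRW2]. Oseledets' theorem then provides a flat in the target, and the law of that flat is a torus-invariant measure on $\Lambda\backslash H$.

For a product of trees this measure has positive entropy in all directions, so the rigidity theorems of Einsiedler, Katok and Lindenstrauss apply. (Fraczyk and Lee [FL] used these methods to recognise lattices in a different setting.) A degree argument in asymptotic cones shows that the target flat almost never goes deep into a cusp unless the source flat does too. This excludes Haar measure on a non-compact quotient.

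When the source is a higher rank lattice, the presence of three root directions in a plane forces the correspondence between the two flats to be linear. An argument along singular directions, in the style of Katok and Spatzier [KS], then gives a joining of unipotent flows. Ratner's theorem and the cusp estimate finish the proof.

### 1.2. Problems

**Problem 1.** In Theorem 4, suppose that $\Lambda$ contains no cocompact lattice of rank $r$. Is every coarse embedding $\Gamma\to\Lambda$ at bounded distance from a virtual homomorphism?

**Problem 2.** Extend the equivalences of Theorem 2 to all discrete subgroups, and Theorem 4 to irreducible lattices in products.

**Problem 3.** Is tree rank additive for direct products of lattices?

## 2. Preliminaries

The letter $C$ denotes a positive constant that may change from line to line.

### 2.1. Discrete subgroups and cusps

A *semisimple group* $H$ is a finite-index subgroup of the real points of a connected semisimple algebraic group. Compact factors are allowed. Let $X=H/K$ be its symmetric space, with basepoint $o$ and rank $r$. Let $A=\exp\mathfrak a$ be a maximal connected split torus such that $Ao$ is a flat, and let $M$ be the centraliser of $A$ in $K$. Put $|g|=d(o,go)$, which is comparable to $\log\|\mathrm{Ad}\,g\|$.

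A discrete subgroup $\Lambda$ carries the proper pseudometric $d(\gamma o,\gamma'o)$. When $\Lambda$ is finitely generated, this gives the same coarse embeddings as a word metric. A quasi-isometric embedding of $F_2^k$ for this pseudometric is also one for a word metric. By volume comparison, for all $z\in X$,

$$\#\{\gamma\in\Lambda: d(z,\gamma o)\le R\}\le Ce^{CR}. \tag{2.1}$$

The *height* of $x=\Lambda h\in\Lambda\backslash H$ is $\mathrm{ht}(x)=d(ho,\Lambda o)$. A probability measure $\mu$ on $\Lambda\backslash H$ is *light* if $\int e^{\kappa\,\mathrm{ht}}d\mu<\infty$ for every $\kappa$.

**Lemma 2.1.** *Let $J<H$ be a connected almost direct product of a semisimple group and a compact group. If an orbit $xJ$ carries a light $J$-invariant probability measure, then it is compact.*

*Proof.* Let $L$ be the product of the non-compact factors of $J$, and suppose $xJ$ is not compact. By the Kazhdan–Margulis theorem [Rag, Ch. XI], the stabiliser of $x$ contains an element $\delta=uk$, where $u\in L$ is a non-trivial unipotent and $k$ lies in a compact group centralising $L$. By Jacobson–Morozov, there is a one-parameter subgroup $l_t$ of $L$ with $l_t^{-1}ul_t=\exp(e^{-t}\log u)$. The elements $l_t^{-1}\delta^jl_t$ with $0\le j\le e^t$ are distinct, fix $xl_t$, and lie in a compact set independent of $t$.

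By (2.1), the stabiliser of a point of height $D$ has at most $Ce^{CD}$ elements in a given compact set. Hence $\mathrm{ht}(xl_t)\ge t/C-C$. Since also $\mathrm{ht}(xl_t)\le Ct+C$, the same count shows that the unit ball of $J$ maps to a neighbourhood of $xl_t$ with multiplicity at most $Ce^{Ct}$. So $\{\mathrm{ht}\ge t/C-C\}$ has measure at least $e^{-Ct}/C$, and the measure is not light. ∎

### 2.2. Asymptotic cones

An asymptotic cone $\mathbf X$ of $X$ is a Euclidean building of dimension $r$. Moreover $H_j(O,O')=0$ for all $j>r$ and all open sets $O'\subseteq O\subseteq\mathbf X$ [KL, §§5.2, 6.1]. We need a standard consequence.

**Lemma 2.2.** *A bilipschitz embedding $\Phi:\mathbb R^r\to\mathbf X$ induces an injection $\tilde H_{r-1}(\mathbb R^r\setminus\{0\})\to\tilde H_{r-1}(\mathbf X\setminus\{\Phi(0)\})$.*

*Proof.* Suppose that $m\neq0$ times the image of the unit sphere bounds a chain missing $\Phi(0)$. Subtract this chain from $m$ times the image of the unit ball, to get an $r$-cycle. Collapsing the complement of a small disc about $\Phi(0)$ maps the support of this cycle to $S^r$, with degree $m$. This map extends to an open neighbourhood $O$ of the support. But $\mathbf X$ is contractible, so $H_r(O)\cong H_{r+1}(\mathbf X,O)=0$. ∎

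### 2.3. Ergodic theory

A random variable $Y$ has an *exponential tail* if
$$\|Y\|_{\exp}=\inf\{s>0:\mathbb E\,e^{|Y|/s}\le2\}$$
is finite. This is a norm, conditional expectations do not increase it, and its closed balls are weakly closed in $L^2$.

We often use *Mautner's lemma*: in a unitary representation, a vector fixed by $b$ is fixed by every $u$ with $b^{-j}ub^j\to1$. We write $\mathrm{ent}_\mu(a)$ for entropy.

**Theorem 2.3** (Ratner [Rat]; Mozes [Mo]). *Let $\Lambda<H$ be discrete and let $\mu$ be a probability measure on $\Lambda\backslash H$.*

1. *If $\mu$ is invariant and ergodic under a group $L$ generated by unipotent one-parameter subgroups, then $\mu$ is the invariant measure on a closed orbit of a closed connected group $J\supseteq L$. This holds for any Lie group $H$.*
2. *If $S<H$ is connected with Lie algebra $\mathfrak{sl}_2(\mathbb R)$, and $\mu$ is invariant under its connected upper triangular subgroup, then $\mu$ is $S$-invariant.*

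**Theorem 2.4** (Einsiedler–Katok [EK]; see [EKL, §§2–3]). *Let $\Lambda<\mathrm{SL}_n(\mathbb R)$ be discrete, and let $\mu$ be an $A$-invariant ergodic probability measure on the quotient. There are $s_{ij}\ge0$ such that*
$$\mathrm{ent}_\mu(e^t)=\sum_{i\ne j}s_{ij}\max(t_i-t_j,0).$$
*If $i,j,k$ are distinct and $s_{ij},s_{jk}>0$, then $s_{ik}>0$ and $\mu$ is invariant under the root subgroup corresponding to $(i,k)$.*

**Theorem 2.5** (Einsiedler–Lindenstrauss [EL, Theorem 1.1]). *Let $\mathbf H$ be a $\mathbb Q$-almost simple group, $H=\mathbf H(\mathbb R)$, and $\Gamma<H$ an arithmetic lattice. Let $\mu$ be an $A$-invariant ergodic probability measure on $\Gamma\backslash H$.*

*After translating $\mu$ by an element of $H$ and conjugating $A$ accordingly, there is an almost direct product $\mathbf L_0\mathbf L_1\cdots\mathbf L_m$ of reductive $\mathbb Q$-subgroups with the following properties. Put $L_i=\mathbf L_i(\mathbb R)$, $A_i=A\cap L_i$ and $\Gamma_i=\Gamma\cap L_i$.*

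1. *$A=\prod A_i$, and $\mu$ is the image of a product of $A_i$-invariant ergodic probability measures $\mu_i$ on $\Gamma_i\backslash L_i$.*
2. *Every element of $A_0$ has zero entropy for $\mu_0$.*
3. *For $i\ge1$ the group $L_i$ is semisimple, and either it has real rank one or $\mu_i$ is $L_i^\circ$-invariant.*

Here we have merged the torus and zero entropy factors of [EL] into $\mathbf L_0$. We have also passed to an ergodic component for the connected torus, which removes a finite average from their statement.

## 3. Main theorem and consequences

**Theorem 3.1.** *Let $\Lambda$ be a discrete subgroup of a semisimple group $H$ of real rank $r$. If $F_2^k$ coarsely embeds in $\Lambda$, then $k\le r$. If $k=r$, then $\Lambda\backslash H$ carries a light $A$-invariant ergodic probability measure $\mu$ such that $\mathrm{ent}_\mu(a)>0$ for all $a\in A\setminus\{1\}$.*

We postpone the proof and first deduce Theorems 1–3.

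### 3.1. Constructing products of trees

The next lemma produces subgroups of the kind used in [FW, BN].

**Lemma 3.2.** *Let $S<H$ be a connected split torus of dimension $k$. Suppose it normalises a connected unipotent subgroup $N$ and acts faithfully on it. Then there is a map $F_2^k\to NS$ whose composition with the orbit map is a quasi-isometric embedding in $X$.*

*Proof.* Let $\mathfrak q$ be a maximal $S$-invariant abelian ideal of $\mathfrak n$. It equals its centraliser $\mathfrak z$ in $\mathfrak n$, since otherwise an $NS$-invariant line in $\mathfrak z/\mathfrak q$ would enlarge it.

Suppose $T\in\mathfrak s$ centralises $\mathfrak q$. By the Jacobi identity $[T,\mathfrak n]\subseteq\mathfrak z=\mathfrak q$, so $(\mathrm{ad}\,T)^2\mathfrak n=0$. As $\mathrm{ad}\,T$ is diagonalisable and the action is faithful, $T=0$. Therefore $\mathfrak q$ contains $k$ weight vectors with linearly independent weights.

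Together with $S$, they generate a product of $k$ copies of the group of increasing affine maps of the line. This product is quasi-isometric to $(\mathbb H^2)^k$, so it contains a quasi-isometric copy of $F_2^k$. In it, $g=\exp(Y)e^t$ has length at most $C(|t|+\log(1+\|Y\|))$. It is undistorted in $H$: the eigenvalues of $g$ give $|t|\le C|g|$, and then $\log(1+\|Y\|)\le C|\exp Y|+C\le C|g|+C$. ∎

Applied to an Iwasawa decomposition, the lemma embeds $F_2^r$ quasi-isometrically in every cocompact lattice of real rank $r$. Semisimple subgroups of $H$ are undistorted, so every full product also contains a quasi-isometrically embedded $F_2^r$.

**Lemma 3.3.** *If $\mathbf H$ is $\mathbb Q$-almost simple and $\mathbb Q$-isotropic, of real rank $r$, then $F_2^{r-1}$ quasi-isometrically embeds in $\mathbf H(\mathbb Z)$.*

*Proof.* Take a maximal proper $\mathbb Q$-parabolic subgroup, with unipotent radical $\mathbf N$. The $\mathbb Q$-split part of the centre of a Levi factor has dimension one. The derived group of that Levi factor has a $\mathbb Q$-anisotropic torus containing one of its maximal $\mathbb R$-split tori [PR, §2]. Multiplying it by the anisotropic part of the centre gives a $\mathbb Q$-anisotropic torus $\mathbf T$ of real rank $r-1$.

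Let $S$ be the connected $\mathbb R$-split part of $\mathbf T(\mathbb R)$. An element of $\mathfrak s$ that centralises $\mathfrak n$ also centralises the opposite nilradical, which is the dual module. These two subalgebras generate $\mathfrak h$, by $\mathbb Q$-simplicity. So $S$ acts faithfully on $N$, and Lemma 3.2 applies. By Godement's criterion, $(\mathbf{NT})(\mathbb Z)$ is cocompact in $(\mathbf{NT})(\mathbb R)$. Thus the image of the embedding stays at bounded distance from $\mathbf H(\mathbb Z)$. ∎

### 3.2. Arithmetic groups

*Proof of Theorem 2.* We have seen that (3) implies (2), and (2) clearly implies (1). By Margulis' arithmeticity theorem [Ma], after passing to finite index and adding compact factors, we may assume that $\Gamma$ is as in Theorem 2.5. Given the equivalence, the last two assertions follow from Theorem 3.1 and Lemma 3.3, since a cocompact lattice is itself a full product.

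Assume (1). Let $\tilde\mu$ be the measure on $\Lambda\backslash H$ from Theorem 3.1, and let $\mu$ be its image in $\Gamma\backslash H$. Then $\mu$ is light. The fibres of the projection are countable, so by ergodicity the conditional measures on them are uniform on finite sets. In particular, $\mu$ and $\tilde\mu$ have the same entropies.

Apply Theorem 2.5. Positivity of entropy gives $A_0=1$. So $\mu_0$ is a point mass, which we translate to the identity coset, and the real ranks of $L_1,\dots,L_m$ add up to $r$.

Lift $\mu_i$ to a $\Gamma_i$-invariant measure on $L_i$. For almost every $l=l_1\cdots l_m$, the conditional measure over $\Gamma l$ is supported on $\{\Lambda\gamma l:\Lambda\gamma\in S(l)\}$, for a finite non-empty set $S(l)\subseteq\Lambda\backslash\Gamma$. We have
$$S(la)=S(l)\quad(a\in A),\qquad S(\gamma l)=S(l)\gamma^{-1}\quad(\gamma\in\Gamma_i).$$
Choose a value $S$ taken on a set of positive measure. After conjugating $\Lambda$ in $\Gamma$, we may assume that $S$ contains the trivial coset. Let $\Delta_i$ be the stabiliser of $S$ in $\Gamma_i$. Then $\Lambda\cap\Delta_i$ has finite index in $\Delta_i$.

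By Fubini, the set $\{l:S(l)=S\}$ has an $A_i$-invariant slice $E_i\subseteq L_i$ of positive measure. It satisfies $\gamma E_i=E_i$ for $\gamma\in\Delta_i$, and $\gamma E_i\cap E_i=\emptyset$ for the other $\gamma\in\Gamma_i$. Hence $\Delta_i\backslash E_i$ injects into $\Gamma_i\backslash L_i$, and by ergodicity $\mu_i$ lifts isomorphically to $\Delta_i\backslash L_i$.

Suppose $L_i$ has real rank one. Then $\mu_i$ has positive entropy, because $A_i$ has positive entropy for $\mu$. The quotient by an elementary group has at most one recurrent geodesic, which is closed and carries no entropy. So $\Delta_i$ is non-elementary, and $\Lambda\cap\Delta_i$ contains a Schottky subgroup.

Otherwise $\mu_i$ is $L_i^\circ$-invariant. The indicator function of $E_i$ is an $A_i$-invariant vector in $L^2(\Delta_i\backslash L_i)$. By Mautner's lemma, $E_i$ is the preimage of a set of positive measure in the compact quotient of $L_i$ by its non-compact factors. It therefore has only finitely many disjoint translates, so $\Delta_i$ has finite index in $\Gamma_i$. Since $\mu$ is light, Fubini's theorem and Lemma 2.1 show that $\Gamma_i$ is cocompact in $L_i$. Thus $\Lambda\cap L_i$ is a cocompact lattice in $L_i$, and (3) follows. ∎

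The groups $L_i$ found in this proof are defined over $\mathbb Q$. We use this to verify Example 2. A non-zero semisimple $\mathbb Q$-subalgebra of $\mathfrak{sl}_2(E)$ spans it over $E$, so has trivial centraliser. It is therefore simple, and is a form of $\mathfrak{sl}_2$ over a subfield $E_0$.

If the tree rank is $r$, there is such a form which is anisotropic and has real rank $r$. Then $E_0\ne E$ and $E_0$ has $r$ archimedean places, so $E$ is CM. Conversely, let $E$ be CM with maximal real subfield $E_0$. The quaternion algebra over $E_0$ ramified exactly at two finite places not split in $E$ provides the required cocompact lattice.

### 3.3. Discrete subgroups of $\mathrm{SL}_n(\mathbb R)$

*Proof of Theorem 3.* Cocompact lattices were dealt with after Lemma 3.2. Conversely, suppose that $F_2^{n-1}$ coarsely embeds in $\Lambda$, and take $\mu$ from Theorem 3.1. Draw an arrow $i\to j$ when $s_{ij}>0$ in Theorem 2.4.

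Let $I$ be a proper non-empty set of indices, and let $t$ be its indicator vector minus a constant. Since $\mathrm{ent}_\mu(e^t)>0$, some arrow leaves $I$. So the graph is strongly connected, and Theorem 2.4 shows that it is complete. As $n\ge3$, the same theorem makes $\mu$ invariant under every root subgroup. Hence $\Lambda$ is a lattice, and it is cocompact by Lemma 2.1. ∎

Theorem 1 follows from Theorem 3 and Lemma 3.3.

## 4. Counting

We treat two kinds of source together.

**(T)** $G=\mathrm{PGL}_2(\mathbb Q_2)^k$, and $\Gamma$ is a product of $k$ free cocompact lattices, so it is quasi-isometric to $F_2^k$. The group $B=\{b_t:t\in\mathbb Z^k\}$ is generated by the matrices $\mathrm{diag}(2,1)$ in the factors, and $U$ is the upper unipotent subgroup.

**(L)** $G$ is a connected centre-free simple Lie group of real rank $k\ge2$, and $\Gamma$ is a lattice. The groups $B=\{b_t:t\in\mathbb R^k\}$ and $U$ are the abelian and unipotent parts of an Iwasawa decomposition.

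A *source root* is a linear form $\alpha$ on $\mathbb R^k$ for which $U$ has a one-parameter subgroup $U_\alpha$, over $\mathbb Q_2$ or $\mathbb R$, on which $u\mapsto b_t^{-1}ub_t$ multiplies norms by $e^{\alpha(t)}$. The source roots span the dual of $\mathbb R^k$. In case (L) they are the positive roots of an irreducible root system. Statements about $U_\alpha$ apply to every such subgroup. Let $m_\alpha$ be the uniform probability measure on its unit ball.

Fix a coarse embedding $f:\Gamma\to\Lambda$, where $\Lambda<H$ is discrete. We only use that $f$ is Lipschitz and has fibres of bounded size.

### 4.1. A stationary random flat

Let $\mathcal F$ be the set of maps $f':\Gamma\to\Lambda$ with $f'(1)=1$ that obey the same two bounds as $f$. It is non-empty and compact, and $\Gamma$ acts on it by $(f'\gamma)(\delta)=f'(\gamma)^{-1}f'(\gamma\delta)$. Let $\Omega$ be the quotient of $\mathcal F\times G$ by the relation $(f',\gamma x)\sim(f'\gamma,x)$. The group $G$ acts on the right, and $\Omega\to\Gamma\backslash G$ is proper.

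The probability measures on $\Omega$ that project to Haar measure form a compact convex set. The amenable group $BU$ fixes one of them, and we let $\mathbb P$ be an ergodic component. By Mautner's lemma, $\mathbb P$ is $B$-ergodic. In case (L) we may take it to project to Haar measure, by Moore's ergodicity theorem.

Let $d_G$ be a left-invariant word metric in case (T), and a left-invariant Riemannian metric in case (L). Choose a Borel fundamental domain $\mathcal D$ consisting of points closest to $1$ in their $\Gamma$-orbits. Each $\omega\in\Omega$ has a unique representative $(f',x)$ with $x\in\mathcal D$. Set
$$c(\omega,g)=f'(\gamma)\quad\text{when }xg\in\gamma\mathcal D.$$
Then $c(\omega,gg')=c(\omega,g)c(\omega g,g')$. Since $\Gamma$ is undistorted in $G$ (by [LMR] in case (L)),

$$|c(\omega,g)|\le C\,d_G(1,g)+\eta(\omega),\qquad\text{where }\eta(\omega)=C(1+d_G(1,x)). \tag{4.1}$$

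The function $\eta$ factors through $\Gamma\backslash G$. It is bounded in case (T). In case (L) it has an exponential tail, by reduction theory [KM, §5].

**Lemma 4.1.** *For all $\omega$, $t$, $R\geq0$ and $\gamma\in\Lambda$,*

$$m_\alpha\{u: c(\omega,ub_t)=\gamma,\ \eta(\omega ub_t)\le R\}\le Ce^{CR-\alpha(t)}, \tag{4.2}$$

$$\mathbb P\big(c(\cdot,b_t)=\gamma\big)\le Ce^{-|t|/C}. \tag{4.3}$$

*Proof.* For $u$ in the set in (4.2), the point $xub_t$ is within $CR$ of one of the boundedly many elements of $f'^{-1}(\gamma)$. If $u$ and $u'$ give the same element, then $d_G(1,b_t^{-1}u^{-1}u'b_t)\le CR$. So $u^{-1}u'$ has norm at most $Ce^{CR-\alpha(t)}$, which proves (4.2).

The laws of $c(\cdot,b_{-t})$ and $c(\cdot,b_t)^{-1}$ agree. So in (4.3) we may assume that $\alpha(t)\ge|t|/C$ for some $\alpha$. By $U$-invariance, the left side of (4.3) is the $\mathbb P\otimes m_\alpha$-probability that $c(\omega,ub_t)=c(\omega,u)\gamma$.

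Outside an event of probability $Ce^{-R/C}$, both $\eta(\omega)$ and $\eta(\omega ub_t)$ are at most $R$. Then $c(\omega,u)$ has at most $Ce^{CR}$ possible values, by (4.1) and (2.1). Apply (4.2) to each value, and take $R$ to be a small multiple of $|t|$. ∎

Define $\phi_\omega:\mathbb Z^k\to X$ by $\phi_\omega(n)=c(\omega,b_n)o$. By (4.1), (4.3) and (2.1), we can fix $\ell\ge1$ such that

$$d(\phi_\omega(m),\phi_\omega(n))\le\ell|m-n|+\eta(\omega b_m), \tag{4.4}$$

and such that $d(\phi_\omega(m),\phi_\omega(n))\le|m-n|/\ell$ has probability at most $Ce^{-|m-n|/C}$.

For $s\ge1$, call $\omega$ *$s$-good* if, for all $m,n\in\mathbb Z^k$,
$$\eta(\omega b_m)\le s+\sqrt{|m|},\qquad d(\phi_\omega(m),\phi_\omega(n))\ge\frac{|m-n|}{\ell}-s-\sqrt{|m|}.$$
The second inequality can only fail if $|m-n|\ge s+\sqrt{|m|}$. Summing over $m$ and $n$ gives

$$\mathbb P(\omega\text{ is not }s\text{-good})\le Ce^{-s/C}. \tag{4.5}$$

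In particular, $\eta(\omega b_n)=o(|n|)$ almost surely.

### 4.2. The flat in the target

**Lemma 4.2.** *There is an injective linear map $\lambda:\mathbb R^k\to\mathfrak a$ such that, for almost every $\omega$, some $h\in H$ satisfies*

$$d(\phi_\omega(n),he^{\lambda n}o)=o(|n|). \tag{4.6}$$

*In particular $k\le r$. If $k=r$, the coset $hMA$ can be chosen measurably and equivariantly: the coset for $\omega b_t$ is $c(\omega,b_t)^{-1}hMA$.*

*Proof.* By (4.1), all moments of $|c(\cdot,b_n)|$ are finite. Oseledets' theorem for $\mathbb Z^k$-actions [BRW1, §2] gives a measurable splitting $\mathfrak h=\bigoplus E_\chi(\omega)$, indexed by linear forms, such that
$$\log\|\mathrm{Ad}\,c(\omega,b_n)^{-1}Y\|=\chi(n)+o(|n|)\qquad(0\ne Y\in E_\chi(\omega)).$$
A vector in $[E_\chi,E_{\chi'}]$ grows at rate at most $\chi+\chi'$ in every direction. Comparing generic opposite directions shows that it lies in $E_{\chi+\chi'}$.

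So multiplication by $-\chi(t)$ on each $E_\chi$ is a derivation, equal to $\mathrm{ad}\,Z_\omega(t)$ for some $Z_\omega(t)\in\mathfrak h$. By construction,
$$\|\mathrm{Ad}(c(\omega,b_n)^{-1}\exp Z_\omega(n))\|=e^{o(|n|)}.$$
The elements $Z_\omega(t)$ commute and are $\mathbb R$-diagonalisable. Hence $Z_\omega=\mathrm{Ad}(h)\circ\lambda$ for some $h\in H$ and some linear $\lambda:\mathbb R^k\to\mathfrak a$, and (4.6) follows.

For fixed $t$ we have $|c(\omega b_n,b_t)|=o(|n|)$, so $Z_{\omega b_t}=\mathrm{Ad}\,c(\omega,b_t)^{-1}\circ Z_\omega$. By ergodicity, $\lambda$ can be chosen independent of $\omega$. It is injective by (4.5) and (4.6). If $k=r$, then $Z_\omega$ determines $h$ modulo the centraliser $MA$ of $\mathfrak a$. ∎

## 5. Proof of Theorem 3.1

From now on $k=r$, and we identify $\mathbb R^r$ with $\mathfrak a$ through $\lambda$. We discard the null set where Lemma 4.2 fails.

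Let $F_\omega=hAo$. Choose $h(\omega)\in hMA/M$ so that $h(\omega)o$ is the point of $F_\omega$ nearest to $o$. Then

$$c(\omega,b_t)\,h(\omega b_t)=h(\omega)\,e^{\tau(\omega,t)} \tag{5.1}$$

defines an additive cocycle $\tau$ with values in $\mathfrak a$. The point $h(\omega)e^{\tau(\omega,t)}o$ is the projection of $c(\omega,b_t)o$ to $F_\omega$. Hence $|\tau(\omega,t)|\le|c(\omega,b_t)|$ and $\tau(\omega,t)=t+o(|t|)$.

### 5.1. Comparing the random flat with $F_\omega$

This subsection applies in both cases (T) and (L). The arguments adapt those of Kleiner and Leeb for quasiflats [KL].

**Lemma 5.1.** *If $\omega$ is $s$-good, then $d(\phi_\omega(n),F_\omega)\le Cs+|n|/2\ell$ for all $n$.*

*Proof.* By (4.6), the function $d(\phi_\omega(n),F_\omega)-|n|/2\ell$ attains its maximum. Suppose that there are $s_j$-good points $\omega_j$ for which the maximum exceeds $js_j$. Let it be attained at $n_j$, and put $D_j=d(\phi_{\omega_j}(n_j),F_{\omega_j})$. Then $s_j=o(D_j)$ and $|n_j|\le2\ell D_j$.

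Rescale by $D_j$ and take an ultralimit based at $n_j$. By goodness and (4.4), we obtain an $\ell$-bilipschitz map $\Phi:\mathbb R^r\to\mathbf X$ and a flat $\mathbf F$ with
$$d(\Phi(0),\mathbf F)=1,\qquad d(\Phi(t),\mathbf F)\le1+|t|/2\ell.$$
On a large sphere, the geodesic homotopy from $\Phi$ to its projection on $\mathbf F$ misses $\Phi(0)$. So does $\mathbf F$, which is contractible. This contradicts Lemma 2.2. ∎

The *index* of a point $z\in F_\omega$ is the lexicographically first $n$ that minimises $d(z,\phi_\omega(n))$. Let $\varrho(\omega)$ be the supremum of $d(o,z)$ over the points of index $0$, or $0$ if there are none. Call $\omega$ *$D$-calm* if $\eta(\omega b_n)\le\sqrt D$ whenever $|n|\le D^2$.

The next proposition is the cusp estimate. What matters is that the rate $\kappa$ is arbitrary.

**Proposition 5.2.** *The functions $d(o,F_\omega)$ and $\varrho(\omega)$ have exponential tails. For every $\kappa$, and all sufficiently large $D$,*
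$$\mathbb P\big(\omega\text{ is }D\text{-calm and }\varrho(\omega)>D\big)\le e^{-\kappa D}.$$

*Proof.* By (4.5) and Lemma 5.1, it suffices to prove two statements.

(a) If $\omega$ is $s$-good, then $\varrho(\omega)\le Cs$.

(b) For every $\kappa$ and all large $D$, if $\omega$ is $\kappa D$-good and $D$-calm, then $\varrho(\omega)\le D$.

If either fails, there are $s_j$-good points $\omega_j$ and points $z_j\in F_{\omega_j}$ of index $0$, such that $R_j=d(o,z_j)\to\infty$ and $s_j=O(R_j)$. Rescale by $R_j$. The maps $\phi_{\omega_j}$ have a well-defined Lipschitz ultralimit $\Phi:\mathbb R^r\to\mathbf X$, by (4.4). In (a), this is because $s_j=o(R_j)$. In (b), where we may use (a), the scale $R_j$ is comparable to the calmness parameter, and it follows from calmness.

The limit $z$ of the $z_j$ lies in the limit flat $\mathbf F$, at distance $1$ from the image of $\Phi$. Let $\Psi$ be the projection of $\Phi$ to $\mathbf F$. Goodness and Lemma 5.1 give a constant $C'$ such that
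$$d(\Phi(t),\Phi(t'))\ge|t-t'|/\ell-C',\qquad d(\Phi(t),\Psi(t))\le|t|/2\ell+C'.$$
On a sphere of large radius $R$, the maps $\Phi$ and $\Psi$ are therefore homotopic in $\mathbf X\setminus\{z\}$.

Regard $\mathbf F$ as a vector space with origin $z$. For $|t|=R$ and $0\le\theta\le1$,
$$|\Psi(t)-\Psi(-\theta t)|\ge R/2\ell-3C'.$$
So, on this sphere, $\Psi$ is homotopic in $\mathbf F\setminus\{z\}$ first to $\Psi-\Psi(0)$, and then to the odd map $\Psi(t)-\Psi(-t)$. By Borsuk's theorem it has odd degree. By Lemma 2.2, the restriction of $\Phi$ to the sphere is non-trivial in $\tilde H_{r-1}(\mathbf X\setminus\{z\})$. But it bounds the image of the ball, which misses $z$. ∎

### 5.2. The invariant measure

*Proof of Theorem 3.1.* We are in case (T). Lemma 4.2 gives $k\le r$, so suppose $k=r$.

**Construction.** The group $\mathbb Z^r$ acts on $\Omega\times\mathfrak a$ by
$$(\omega,t)\cdot n=(\omega b_n,\ t-\tau(\omega,n)).$$
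This action preserves $\mathbb P\otimes\mathrm{Leb}$ and commutes with translations of $\mathfrak a$. By (5.1), the set
$$\Sigma=\{(\omega,t):h(\omega)e^to\text{ has index }0\}$$
is a fundamental domain. Its measure is positive and at most $C\,\mathbb E\varrho^r<\infty$, and we normalise it. The translation action on the quotient is ergodic, because $\mathbb P$ is.

The map $(\omega,t)\mapsto\Lambda h(\omega)e^t$ is $\mathbb Z^r$-invariant. It thus pushes the measure on $\Sigma$ to an $A$-invariant ergodic probability measure on $\Lambda\backslash H/M$. Since $M$ is compact, this is the image of an $A$-invariant ergodic probability measure $\mu$ on $\Lambda\backslash H$.

The image of $(\omega,t)\in\Sigma$ has height at most $\varrho(\omega)$. In case (T), all points are $D$-calm once $D$ is large. By Proposition 5.2, $\mathbb E(\varrho^re^{\kappa\varrho})<\infty$ for every $\kappa$. So $\mu$ is light.

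**Entropy.** Suppose that $a=e^w\neq1$ has zero entropy. Choose a measurable section $\sigma:\Lambda\backslash H\to H$ with $|\sigma(x)|=\mathrm{ht}(x)$. Define $\gamma_j(x)\in\Lambda$ by
$$\sigma(x)a^j=\gamma_j(x)\,\sigma(xa^j).$$
The function $|\gamma_1|$ is integrable, so by (2.1) the random variable $\gamma_1$ has finite Shannon entropy. Since $\gamma_j(x)$ is the product of the $\gamma_1(xa^i)$ for $i<j$, its Shannon entropy is $o(j)$. Hence, for any $\varepsilon>0$, there are sets $S_j\subseteq\Lambda$ with $|S_j|\le e^{\varepsilon j}$ and $\mu(\gamma_j\in S_j)\to1$.

Couple a random point $(\omega,t)\in\Sigma$ with a point $x$ of law $\mu$, so that they have the same image in $\Lambda\backslash H/M$. There is then a random $\delta\in\Lambda$ with $\delta\sigma(x)M=h(\omega)e^t$. Choose $n_j\in\mathbb Z^r$ at bounded distance from $jw$. The point $\delta\gamma_j(x)o$ is at distance $\mathrm{ht}(xa^j)$ from $h(\omega)e^{t+jw}o$. By (4.6), it is within $\varepsilon j$ of $\phi_\omega(n_j)$ with probability tending to $1$.

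Fix a value that $\delta$ takes with positive probability. By (2.1), the element $c(\omega,b_{n_j})$ lies in a deterministic set of size $Ce^{C\varepsilon j}$, with probability bounded away from $0$ for large $j$. For small $\varepsilon$, the $\mathbb P$-probability of this event tends to $0$ by (4.3). This is a contradiction, since the law of $\omega$ in the coupling is absolutely continuous with respect to $\mathbb P$. ∎

## 6. Proof of Theorem 4

Replacing $\Gamma$ by a torsion-free finite-index subgroup and passing to the adjoint group, we may assume that we are in case (L), with $k=r$. Identities between functions on $\Omega$ are meant almost everywhere, for each fixed group element.

### 6.1. Root groups

For a source root $\alpha$ and $p>0$, let $\mathfrak v_{\alpha,p}$ consist of the $Y\in\mathfrak h$ with $\mathrm{Ad}(e^{-t})Y=e^{p\alpha(t)}Y$ for all $t\in\mathfrak a$. Put $\mathfrak v_\alpha=\bigoplus_p\mathfrak v_{\alpha,p}$ and $V_\alpha=\exp\mathfrak v_\alpha$. For $v=\exp\sum_p Y_p\in V_\alpha$, set $\|v\|_\alpha=\max_p\|Y_p\|^{1/p}$, using a $K$-invariant norm on $\mathfrak h$. This quantity is invariant under conjugation by $M$, and
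$$\|e^{-t}ve^t\|_\alpha=e^{\alpha(t)}\|v\|_\alpha .$$

For $u\in U_\alpha$, choose representatives in $H$ of the cosets $h(\cdot)$ and put
$$q(\omega,u)=h(\omega)^{-1}c(\omega,u)\,h(\omega u).$$

**Lemma 6.1.** *We have $q(\omega,u)\in vMA$ for a unique $v\in V_\alpha$. The function $\psi(\omega,u)=\log\|v\|_\alpha$ is almost surely finite and has an exponential tail with respect to $\mathbb P\otimes m_\alpha$.*

*Proof.* If $\alpha(n)\le0$, then $ub_n=b_nu'$ with $u'$ bounded. So $c(\omega,ub_n)o$ is within $C+\eta(\omega b_n)=o(|n|)$ of $\phi_\omega(n)$. Apply (4.6) to $\omega$ and to $\omega u$. The convex function $t\mapsto d(e^to,qe^to)$ is then sublinear on the half-space $\alpha\le0$, and so is bounded on each ray there. Thus $q$ lies in the parabolic subgroups defined by all these rays, whose intersection is $V_\alpha MA$.

The Iwasawa projection to $\mathfrak a$ does not increase distances, so $|v|\le2|q|$ and $\psi\le C(1+|q|)$. By (4.1) and Proposition 5.2, $|q|$ has an exponential tail. This controls the positive part of $\psi$.

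For the negative part, let $T\geq1$. Choose $t$ with $\alpha(t)=T$ and $|t|\le CT$, and let $R=\varepsilon T$ with $\varepsilon\le1$. Outside an event of probability $Ce^{-R/C}$, the numbers
$$\eta(\omega),\quad\eta(\omega ub_t),\quad d(o,F_\omega),\quad d(o,F_{\omega ub_t})$$
are all at most $R$. The point $y=c(\omega,ub_t)o$ is then within $CT$ of $o$, and within $R$ of the flat $c(\omega,u)F_{\omega u}=h(\omega)vAo$. So it is within $R$ of some point $h(\omega)ve^{t'}o$ with $|t'|\le CT$.

Suppose that $\psi\le-C'T$, for a large enough constant $C'$. Then $\|e^{-t'}ve^{t'}\|_\alpha\le1$, so $y$ is within $R+C$ of $h(\omega)e^{t'}o\in F_\omega$. By (2.1), $c(\omega,ub_t)$ lies in a set of size at most $CT^re^{CR}$ that depends only on $\omega$ and $T$. By (4.2), this has probability at most $CT^re^{CR-T}$. Taking $\varepsilon$ small completes the proof. ∎

If $t\in\ker\alpha$, then $b_t$ commutes with $u$. By (5.1), up to multiplication by $M$ on both sides,
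$$q(\omega b_t,u)=e^{-\tau(\omega,t)}\,q(\omega,u)\,e^{\tau(\omega u,t)}.$$
Hence the function $\psi_\alpha(\omega)=\int\psi(\omega,u)\,dm_\alpha(u)$, which has an exponential tail, satisfies

$$\alpha(\tau(\omega,t))=\psi_\alpha(\omega b_t)-\psi_\alpha(\omega)\qquad(t\in\ker\alpha). \tag{6.1}$$

### 6.2. Linearising the cocycle

**Lemma 6.2.** *There is $\beta:\Omega\to\mathfrak a$, with an exponential tail, such that*
$$\tau(\omega,t)=t+\beta(\omega)-\beta(\omega b_t).$$

*Proof.* Let $\alpha_1,\dots,\alpha_r$ be the simple source roots, and put
$$\theta_i(\omega,t)=\alpha_i(\tau(\omega,t))-\psi_{\alpha_i}(\omega b_t)+\psi_{\alpha_i}(\omega).$$
By (6.1), this cocycle vanishes for $t\in\ker\alpha_i$. So the function $\theta_i(\cdot,t)$ depends only on $\alpha_i(t)$, and is invariant under $\ker\alpha_i$. Its mean is $\alpha_i(t)$, by the ergodic theorem and the estimate $\tau(\omega,t)=t+o(|t|)$.

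Choose $j$ adjacent to $i$ in the Dynkin diagram, so that $\alpha_i+\alpha_j$ is a source root. By (6.1) for this root, $\theta_i(\cdot,t)+\theta_j(\cdot,t)$ is bounded in $\|\cdot\|_{\exp}$ as $t$ ranges over $\ker(\alpha_i+\alpha_j)$.

Take the conditional expectation with respect to the $\ker\alpha_i$-invariant sets. The first summand is unchanged. The second becomes invariant under $\ker\alpha_i+\ker\alpha_j=\mathfrak a$, so it becomes its mean $\alpha_j(t)=-\alpha_i(t)$. As $\alpha_i$ takes all values on $\ker(\alpha_i+\alpha_j)$, we conclude that $\theta_i(\cdot,t)-\alpha_i(t)$ is bounded in $\|\cdot\|_{\exp}$ over all $t$.

This holds for each $i$, so the cocycle $\tau(\cdot,t)-t$ is bounded in $\|\cdot\|_{\exp}$. Let $\beta$ be a weak $L^2$ limit of its averages over large cubes in $\mathfrak a$. Averaging the cocycle identity gives the formula. ∎

We now replace $h(\omega)$ by $h(\omega)e^{\beta(\omega)}$. Then $|h(\omega)|$ still has an exponential tail, and (5.1) becomes
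$$c(\omega,b_t)\,h(\omega b_t)=h(\omega)e^t.$$
The element $q(\omega,u)$ changes only by factors in $A$, so it still lies in $V_\alpha MA$. By Lemma 6.1 it lies outside $MA$ almost surely, for almost every $u$ in the unit ball. Conjugating by $B$ extends this to every $u\ne1$ in $U_\alpha$.

### 6.3. A joining of unipotent flows

The groups $V_\alpha$ are all contracted by a common element of $A$. So they generate a unipotent group $V$, normalised by $MA$.

Let $\hat\Omega$ be the set of pairs $\hat\omega=(\omega,g)$ with $gM=h(\omega)$, with Haar measure on the fibres. For $p\in BU$ there is a unique $v(\hat\omega,p)\in AV$ such that
$$g\,v(\hat\omega,p)M=c(\omega,p)\,h(\omega p).$$
Indeed, existence holds for elements of $B$ and of the groups $U_\alpha$, and passes to products. Uniqueness holds because $AV\cap M=1$.

The formula
$$\hat\omega p=\big(\omega p,\ c(\omega,p)^{-1}g\,v(\hat\omega,p)\big)$$
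defines an action of $BU$, for which $v$ is a cocycle. It commutes with $M$, so it preserves the measure. Pass to an ergodic component. This component projects onto $\mathbb P$, and it is $B$-ergodic by Mautner's lemma. The map $x(\hat\omega)=\Lambda g$ satisfies

$$x(\hat\omega p)=x(\hat\omega)\,v(\hat\omega,p),\qquad v(\hat\omega,b_t)=e^t. \tag{6.2}$$

The cocycle identity gives

$$v(\hat\omega b_t,\,b_t^{-1}ub_t)=e^{-t}v(\hat\omega,u)e^t. \tag{6.3}$$

As $u\to1$, we have $c(\omega,u)=1$ with probability tending to $1$, and $h(\omega u)\to h(\omega)$ in probability. So $v(\cdot,u)\to1$ in probability. By (6.3), the law of the $A$-component of $v(\cdot,u)$ does not change when $u$ is contracted by $B$. That component is therefore trivial. Thus

$$v(\hat\omega,u)\in V_\alpha\setminus\{1\}\qquad(u\in U_\alpha\setminus\{1\}). \tag{6.4}$$

Let $\mu$ be the law of $x$. It is $A$-invariant and ergodic. Let $\nu$ be the joint law, on $\Gamma\backslash G\times\Lambda\backslash H$, of the projection of $\omega$ and of $x$.

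**Lemma 6.3.** *The measure $\nu$ is invariant under a one-parameter group $(u(s),\exp sY)$, where $u(s)$ is non-trivial and unipotent in $G$, and $Y\neq0$ is a root vector for $A$ in $\mathfrak h$.*

*Proof.* Let $\alpha$ be the sum of two adjacent simple source roots, and write $U_\alpha=\{u(s)\}$. By (6.3), the function $v(\cdot,u(s))$ is invariant under $\ker\alpha$. No simple root vanishes on $\ker\alpha$, and the simple root spaces generate the Lie algebra of $U$. By Mautner's lemma, $v(\cdot,u(s))$ is $U$-invariant.

The cocycle identity now makes $v(\hat\omega,u(s))$ multiplicative in $s$. Put $Y=\log v(\cdot,u(1))$. Then $v(\hat\omega,u(s))=\exp sY(\hat\omega)$ for rational $s$, and for all $s$ by continuity in probability.

By (6.3), the component of $Y$ in $\mathfrak v_{\alpha,p}$ satisfies $Y_p(\hat\omega b_t)=e^{(p-1)\alpha(t)}Y_p(\hat\omega)$. Poincaré recurrence forces $Y_p=0$ for $p\ne1$, and ergodicity makes $Y_1$ constant. It is non-zero by (6.4). Now apply (6.2). ∎

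**Lemma 6.4.** *The measure $\mu$ is the invariant measure on a closed orbit of a connected group $J=LQ$. Here $L\supseteq A\cup\exp\mathbb RY$ is simple and acts ergodically, and $Q$ is compact and centralises $L$.*

*Proof.* Let $\mathfrak l_0$ be generated by the root vectors whose one-parameter groups preserve $\mu$. It contains $Y$. Let $\vartheta$ be the Cartan involution. For any such root vector $Y'$, the vectors $Y'$, $\vartheta Y'$ and $[Y',\vartheta Y']\in\mathfrak a$ span a copy of $\mathfrak{sl}_2(\mathbb R)$. By Theorem 2.3(2), the corresponding group preserves $\mu$.

So $\mathfrak l_0$ is $\vartheta$-stable, normalised by $A$, and generated by copies of $\mathfrak{sl}_2(\mathbb R)$. It is therefore semisimple without compact factors. Let $L$ be the connected group of one of its simple ideals $\mathfrak l$. The algebra $\mathfrak l_0+\mathfrak a$ is reductive. Hence there is a splitting $\mathfrak a=\mathfrak a_L\oplus\mathfrak a'$, with $\mathfrak a_L=\mathfrak a\cap\mathfrak l\ne0$, such that each root of $\mathfrak l_0$ vanishes on one of the summands.

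By Theorem 2.3(1), the $L$-ergodic component of almost every $x$ is the invariant measure on a closed orbit $xJ_x$. We have $J_{xa}=a^{-1}J_xa$ for $a\in A$. Recurrent points of a split one-parameter group in a Grassmannian are fixed, so $A$ normalises $J_x$. By ergodicity, $J_x=J$ is constant. In particular $J$ preserves $\mu$, and the root spaces of $\mathfrak j$ lie in $\mathfrak l_0$.

Let $\alpha$ be a source root that does not vanish on $\mathfrak a_L$. The ergodic component containing $x(\hat\omega)$ is an $\mathfrak a_L$-invariant function of $\hat\omega$. By Mautner's lemma it is $U_\alpha$-invariant, so $xv(\hat\omega,u)\in xJ$ for $u\in U_\alpha$.

The orbit $xJ$ is an embedded submanifold, and $v(\cdot,u)\to1$ in probability as $u\to1$. So for small $u\neq1$ we have $\log v(\hat\omega,u)\in\mathfrak j$ with positive probability. By (6.4), $\mathfrak j\cap\mathfrak v_\alpha\neq0$. Thus $\alpha$ is proportional to a root of $\mathfrak l_0$, and it vanishes on $\mathfrak a'$.

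Every source root therefore vanishes on $\mathfrak a_L$ or on $\mathfrak a'$. If $\mathfrak a'\ne0$, there would be adjacent simple roots of the two kinds, and their sum would vanish on neither. So $A\subseteq L$ and $\mathfrak l_0=\mathfrak l$, and $\mu$ is a single $L$-ergodic component. The root spaces of $\mathfrak j$ generate $\mathfrak l$, so $\mathfrak l$ is an ideal of $\mathfrak j$. Finally, the centraliser of $L$ in $H$ is compact, because $L$ has real rank $r$. ∎

### 6.4. Conclusion

*Proof of Theorem 4.* Let $\Lambda g_0J$ be the orbit from Lemma 6.4, and let $\Delta=J\cap g_0^{-1}\Lambda g_0$. This is a lattice in $J$. We show that it is cocompact or commensurable with $\Gamma$. The theorem then holds for $g_0Jg_0^{-1}$.

**Case 1: $\nu$ is the product of its marginals.** Let $E_D$ be the event that $\eta(\omega b_n)\le\sqrt D$ for all $|n|\le2D^2$. Its probability tends to $1$ as $D\to\infty$. It depends only on the projection of $\omega$ to $\Gamma\backslash G$, so it is independent of $x$.

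Fix $\kappa$, and let $D$ be large. Outside an event of probability $e^{-\kappa D}$, the point $\omega$ is $D^{3/2}$-good and $z=h(\omega)o\in F_\omega$ is within $D^{3/2}$ of $o$. The index $n$ of $z$ then satisfies $d(o,\phi_\omega(n))\le2D^{3/2}$, so $|n|\le D^2$.

If in addition $E_D$ holds and $\mathrm{ht}(x)>D$, then $\omega b_n$ is $D$-calm and
$$\varrho(\omega b_n)\ge d(z,\phi_\omega(n))\ge d(z,\Lambda o)>D.$$
Summing Proposition 5.2 over $n$ gives
$$\mathbb P(E_D)\,\mu(\mathrm{ht}>D)\le CD^{2r}e^{-\kappa D}.$$
Since $\kappa$ is arbitrary, $\mu$ is light. By Lemma 2.1, $\Delta$ is cocompact.

**Case 2: $\nu$ is not the product of its marginals.** Regard $\nu$ as a measure on $\Gamma\backslash G\times\Delta\backslash J$. By Moore's theorem, both marginals are ergodic for the unipotent flow of Lemma 6.3. So some ergodic component of $\nu$ for this flow has the same marginals and is not their product.

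By Theorem 2.3(1), this component is the invariant measure on an orbit of a closed connected subgroup $I<G\times J$. Since both marginals are Haar measures, $I$ projects onto both factors. Hence $I\cap G$ is normal in $G$. It is not all of $G$, because the component is not a product, so it is trivial. Therefore $I$ is the graph of an epimorphism $J\to G$, whose kernel is compact by Lemma 6.4.

A point stabiliser in $I$ is a lattice. Its two projections are lattices contained in conjugates of $\Delta$ and $\Gamma$, so they have finite index in them. The projection to $J$ is injective. The projection to $G$ has finite kernel, which we remove using Selberg's lemma. Thus $\Delta$ and $\Gamma$ are commensurable. ∎
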